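\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{notation}[subsubsection]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\newcommand{\A}{\mathbb A}
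\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\pD}{{}^{\mathrm{p}}\!D}

\title[Cohen--Lenstra moments in short intervals and progressions]
{Square-root cancellation for the Cohen--Lenstra moments in short
intervals and progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Cohen--Lenstra moments over $\F_q(t)$, for $q$ large, in every
short interval and every primitive progression of squarefree modulus that
contains at least $X^\varepsilon$ of the $X$ monic polynomials of a given
degree. When the interval or progression is sparse enough, the error term
approaches square-root cancellation. The same holds for counts of $G$-covers,
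for any finite group $G$ and any conjugacy class generating it.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $q$ be a power of a prime $p$ and let $1\le h<n$. By a \emph{slice} of
dimension $h$ in degree $n$ we mean a set of $q^h$ polynomials
\[
\Lambda=\{f_0+Mw \;:\; w\in\F_q[t],\ \deg w<h\},
\]
where $f_0$ is monic of degree $n$ and one of the following holds:
\begin{enumerate}
\item $M=1$, in which case $\Lambda$ is a \emph{short interval};
\item $M$ is monic and squarefree of degree $n-h$ and is prime to $f_0$, in
which case $\Lambda$ is a \emph{progression}.
\end{enumerate}
Write $\Lambda^\circ$ for the set of squarefree elements of $\Lambda$. For $q$
odd and $f$ squarefree, put $\mathscr O_f:=\F_q[t][\sqrt f]$. Given constants
$I,J>0$, our error terms will have exponent
\begin{equation}\label{equation:theta}
\theta:=\max\left\{\frac{h+\lceil h/p\rceil+1}{2},\ \ h-\frac{n-J}{2I}\right\}.
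\end{equation}

\begin{theorem}\label{theorem:cl}
Let $H$ be a finite abelian group of odd order. There exist $I,J>0$, depending
only on $H$, with the following property. Suppose $q$ is prime to $2|H|$ and
$n>J$. Set $\mu:=|(\wedge^2H)[q-1]|$ for $n$ odd and
$\mu:=|(\wedge^2H)[q-1]|/|H|$ for $n$ even. Then every slice $\Lambda$ of
dimension $h$ in degree $n$ satisfies
\[
\Bigl|\sum_{f\in\Lambda^\circ}\bigl(|\Surj(\Cl(\mathscr O_f),H)|-\mu\bigr)\Bigr|
\le(2^{11}|H|)^n\,q^{\theta}.
\]
\end{theorem}

\begin{corollary}\label{corollary:cl}
In the setting of Theorem~\ref{theorem:cl}, fix $\varepsilon>0$, and fix $q$
sufficiently large in terms of $H$ and $\varepsilon$.
\begin{enumerate}
\item Uniformly over all slices with $h\ge\varepsilon n$, the average of
$|\Surj(\Cl(\mathscr O_f),H)|$ over $\Lambda^\circ$ is $\mu+o(1)$ as
$n\to\infty$.
\item If $\varepsilon n\le h\le(n-J)/I$, the sum in Theorem~\ref{theorem:cl}
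has absolute value at most
$q\,|\Lambda|^{\frac12+\frac1{2p}+\varepsilon}$.
\end{enumerate}
\end{corollary}

The argument is not special to class groups. Both Theorem~\ref{theorem:cl} and
the next result are instances of Theorem~\ref{theorem:main}, which treats an
arbitrary finite group.

\begin{theorem}\label{theorem:sd}
Let $d\ge3$. There exist $I,J>0$, depending only on $d$, with the following
property. Suppose $p>d$ and $n>J$. Let $N_d(f)$ be the number of isomorphism
classes of degree $d$ field extensions of $\F_q(t)$ whose ring of integers has
discriminant $(f)$ over $\F_q[t]$. Let $\sigma$ be the number of conjugacy
classes of sign $(-1)^n$ in $S_d$. Then every slice $\Lambda$ of dimension $h$
in degree $n$ satisfies
\[
\Bigl|\sum_{f\in\Lambda^\circ}(N_d(f)-\sigma)\Bigr|\le(2^{10}d^2)^n\,q^\theta.
\]
\end{theorem}

For short intervals, these estimates reflect a topological fact. Let $G$ be a
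finite group generated by a conjugacy class $c$, and let
$\CHur^{G,c}_n\to\Conf_n$ be the Hurwitz space of connected covers. Once enough
coefficients of the branch polynomial are fixed, the stable range covers every
degree except the top two.

\begin{theorem}\label{theorem:topology}
There exist $I,J>0$, depending only on $(G,c)$, with the following property. Let
$\Lambda^\circ\subset\Conf_n(\C)$ be obtained by fixing all but the last $h$
coefficients, and let $Z_\Lambda$ be its preimage in a connected component $Z$
of $\CHur^{G,c}_n$. Then $H_i(Z_\Lambda,\Q)\to H_i(\Lambda^\circ,\Q)$ is an
isomorphism for $i<\min\{h-1,(n-J)/I\}$. In particular, if $h\le(n-J)/I$, it is
an isomorphism for all $i\notin\{h-1,h\}$.
\end{theorem}

\begin{remark}
Ellenberg, Venkatesh, and Westerland \cite{EVW16} proved homological stability
for the Hurwitz spaces governing class groups. Landesman and Levy computed the
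stable homology for dihedral groups \cite{LL24a}, for non-splitting classes
\cite{LL24b}, and in general \cite{LL25a,LL25b}. They deduced the moments $\mu$,
and a form of Bhargava's conjecture, for the average over \emph{all}
discriminants of degree $n$. Ma \cite{Ma26} has since improved the power saving
in those averages. Since $|f|$ only sees the degree of $f$, such estimates do
not by themselves say anything about a short interval.

Over $\Q$, even for cubic fields, the error term of \cite{BTT24} gives intervals
of length $X^{2/3+\varepsilon}$, and \cite{KLST25} gives moduli up to about
$X^{1/2}$ on average. Our results hold for each interval of length
$X^\varepsilon$ and each squarefree modulus up to $X^{1-\varepsilon}$.
\end{remark}

\begin{remark}
The closest earlier work is that of Sawin \cite{Saw21,Saw24}, who obtained
estimates approaching square-root cancellation in the same two kinds of slices
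for functions of the factorization type of $f$. We take from him the strategy of
bounding the support of vanishing cycles, which goes back to Katz's appendix to
\cite{Hoo91}. The dimension count in Lemma~\ref{lemma:interval-critical} is also
his. The sheaves attached to factorization types become constant once the roots
of $f$ are ordered. The sheaves attached to Hurwitz spaces stay ramified along
the diagonals. Consequently we need transversality to every stratum of the
discriminant, a different bound on Betti numbers, and a different computation of
the main term.
\end{remark}

\begin{remark}
We do not prove the Cohen--Lenstra conjecture for any fixed $q$. As in
\cite{LL24b}, the field must be large in terms of $H$. We also do not treat
moduli with repeated factors. One should not expect to remove the second entry
in \eqref{equation:theta}, because the count of all cubic fields already has a
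secondary term of order $X^{5/6}$ \cite{TT13}.
\end{remark}

\subsection{Proof outline}

After subtracting its expected value, the number of covers branched over $f$ is
the trace function of a local system $\cL$ on $\Conf_n$. By the theorems of
Landesman and Levy, $\cL$ has no homology in a linear range of degrees. We wish
to transport this vanishing to a slice.

We order the roots of $f$ and compactify. Translating or rescaling a cluster of
coincident roots gives a vector field tangent to the boundary. These vector
fields show that the slice is transverse to the singularities of $\cL$ away from
a locus of dimension about $h/p$. For a short interval, the slice is a complete
intersection of ample divisors, and we obtain a Lefschetz theorem comparing it
with $\Conf_n$. For a progression, we instead find that the cohomology in large
degrees forms a local system as the residue class varies. This reduces the
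problem for one residue class to a mean square estimate over all of them, which
we prove using Dirichlet characters. Finally, to keep $q$ fixed as $n$ grows, we
bound the Betti numbers of the slice exponentially by lifting it to
characteristic $0$.

\subsection{Outline of paper}

Section~\ref{section:notation} fixes notation and recalls the stable homology of
Hurwitz spaces. Section~\ref{section:compactifications} contains the
compactifications and the bound on Betti numbers. We treat short intervals in
Section~\ref{section:intervals} and progressions in
Section~\ref{section:progressions}. The theorems above are deduced in
Section~\ref{section:moments}.

\section{Notation for Hurwitz spaces and their sheaves}
\label{section:notation}

\begin{notation}\label{notation:spaces}
We identify $\A^n$ with the scheme of monic polynomials of degree $n$, and let
$\Conf_n\subset\A^n$ be the locus where the discriminant is invertible. The
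ordered configuration space $\PConf_n$ is an $S_n$-torsor over $\Conf_n$ via
$x\mapsto f_x:=\prod_a(t-x_a)$. For a finite set $S$ of points of $\A^1$, let
$U_S\subset\Conf_n$ be the locus where $f(s)$ is invertible for all $s\in S$.
A tilde denotes the pullback of a space or a sheaf to $\PConf_n$. We also view a
slice $\Lambda$ as an affine subspace of $\A^n$, so that
$\Lambda^\circ=\Lambda\cap\Conf_n$. We always write $m:=n-h$.

For $G$ a finite group generated by a conjugacy class $c$, the space
$\CHur^{G,c}_n$ is the covering space of $\Conf_n(\C)$ associated to the Hurwitz
action of the braid group $B_n$ on the tuples in $c^n$ that generate $G$.
\end{notation}

\begin{notation}\label{notation:sheaves}
Let $k:=\overline{\F}_q$. Let $W\subset W'$ be the rings of Witt vectors of
$\F_q\subset k$, and fix an embedding $W'\to\C$. Fix a prime $\ell\ne p$ and an
isomorphism of $E:=\overline{\Q}_\ell$ with $\C$.

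A \emph{liftable sheaf} is a lisse $E$-sheaf $\cL$ on $\Conf_{n,W}$ whose
restriction to $\Conf_{n,\F_q}$ is pure of weight $0$. We write $\tr_\cL(f)$ for
the trace of geometric Frobenius at $f$. The cohomology of a variety over $\F_q$
is always taken after base change to $k$. We use freely the
Grothendieck--Lefschetz trace formula, and Deligne's theorem \cite{Del80} that
$H^i_c$ of a sheaf of weight $0$ has weights at most $i$.
\end{notation}

\begin{definition}\label{definition:hurwitz-cover}
A \emph{Hurwitz cover of type $(G,c)$} is a finite \'etale map
$Z\to\Conf_{n,W}$ such that each component of $Z_\C$ is, as a covering space of
$\Conf_n(\C)$, a quotient of a component of $\CHur^{G,c}_n$. We write $\deg Z$
for its degree and $\kappa(Z)$ for the number of components of $Z_k$ fixed by
Frobenius.
\end{definition}

For instance, if $q$ is prime to $|G|$ and $c$ is stable under $q$th powers, the
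moduli space of connected $G$-covers of $\PP^1$ with inertia in $c$, unramified
and trivialized over $\infty$, is a Hurwitz cover.

We now state the topological input. For $S\subset\C$ finite and $N\ge1$, let
$Y_{S,N}\to U_S(\C)$ be the $(\Z/N\Z)^S$-cover obtained by extracting an $N$th
root of each $f(s)$.

\begin{theorem}[Landesman--Levy]\label{theorem:ll}
There exist $I,J>0$, depending only on $(G,c)$, such that for all $S$ and $N$,
every component $Z$ of $\CHur^{G,c}_n$, and $n>Ii+J$, the projection
$Z\times_{\Conf_n}Y_{S,N}\to Y_{S,N}$ induces an isomorphism on $H_i(-,\Q)$.
\end{theorem}

For $S=\emptyset$ this is \cite[Theorem 1.4.2]{LL25a}, and that case suffices for
short intervals. In general it is \cite[Theorem 1.4.9]{LL25b}, whose constants
depend on the rack but not on the module. One applies it to the bijective
Hurwitz module $c^n\times(\Z/N\Z)^S$, on which $\pi_1(U_S)$ acts through
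$B_n\times\Z^S$. The map $\pi_1(U_S)\to B_n\times\Z^S$ is surjective, since a
small loop of one point around $s$ is trivial in $B_n$. Thus
$Z\times_{\Conf_n}Y_{S,N}$ is a single component of the associated space. The
cited theorem identifies its homology with that of the corresponding space for
the one-element rack, which is a quotient of $Y_{S,N}$. This gives the form
above, because finite covers are surjective on rational homology.

By a \emph{Kummer sheaf} on $U_S$ we mean the pullback, along
$f\mapsto(f(s))_{s\in S}$, of a tame rank one local system of finite order on
$\mathbb G_m^S$.

\begin{lemma}\label{lemma:twisted-vanishing}
Let $\phi:Z\to\Conf_n(\C)$ be a quotient of a component of $\CHur_n^{G,c}$, and
write $\phi_*\C=\C\oplus\cL$. For every $S$ and every Kummer sheaf $\cK$ on
$U_S(\C)$,
\[
H^i_c(U_S(\C),\cL\otimes\cK)=0\qquad\text{for } i>2n-(n-J)/I.
\]
\end{lemma}

\begin{proof}
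Passing to a quotient replaces $\cL$ by a summand, so we may assume that $Z$ is
a component. Theorem~\ref{theorem:ll} says that $H_j(Y_{S,N},\cL)=0$ for
$j<(n-J)/I$. This group is the direct sum of the groups
$H_j(U_S,\cL\otimes\cK)$ over the Kummer sheaves of order dividing $N$. The
claim follows by Poincar\'e duality.
\end{proof}

\section{Compactifications and Betti numbers}
\label{section:compactifications}

This section collects the tools common to both kinds of slice. In
\S\ref{subsection:resolutions} we give a criterion for local acyclicity that can
be checked with vector fields. In \S\ref{subsection:betti} we bound the Betti
numbers of a liftable sheaf on an arbitrary affine subspace.

\subsection{Resolutions of the boundary}\label{subsection:resolutions}

\begin{notation}\label{notation:resolution}
We use two compactifications $P^\circ\subset P$, namely
\[
\PConf_n\subset\PP^n\qquad\text{and}\qquad\widetilde U_S\subset(\PP^1)^n.
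\]
Both are defined over $W'$, after lifting $S\subset k$ to a subset of $W'$. In
both cases the boundary $P-P^\circ$ is a hyperplane arrangement in suitable
local coordinates. Its \emph{flats} are the components of the intersections of
boundary components. Blowing up the strict transforms of the flats, in order of
increasing dimension, makes the boundary a relative strict normal crossings
divisor \cite{DP95}. A \emph{resolution} $\beta:P'\to P$ is this blow-up,
followed by any sequence of blow-ups in intersections of boundary components. We
write $D\subset P'$ for the boundary.
\end{notation}

\begin{lemma}\label{lemma:vector-fields}
A vector field on an open set $V\subset P$ which is tangent to each boundary
component extends to a vector field on $\beta^{-1}(V)$ which is logarithmic
along $D$.
\end{lemma}

\begin{proof}
A derivation that preserves some ideals preserves their sums. It also acts on
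the Rees algebra of each ideal it preserves, so it extends to the blow-up of that
ideal. The extension preserves the exceptional ideal and the ideals of the strict
transforms. Now induct on the number of blow-ups.
\end{proof}

\begin{lemma}\label{lemma:comparison}
Let $\cG$ be a lisse sheaf on $U_{S,W'}$. Then $\widetilde\cG_k$ is tame along
the boundary of any resolution. The groups $H^i(U_S,\cG)$ and $H^i_c(U_S,\cG)$
are the stalks of lisse sheaves on $\Spec W'$, and hence agree over $k$ and over
$\C$.
\end{lemma}

\begin{proof}
The generic points of $D$ have characteristic $0$, so tameness follows from the
relative form of Abhyankar's lemma \cite[XIII, 2.3 and 5.5]{SGA1}. The second
claim then holds for $\widetilde\cG$ by
\cite[Th.\ finitude, Appendice, 1.3.3 and 2.4]{SGA4h}, and we take
$S_n$-invariants. Compare \cite[Proposition 7.7]{EVW16}.
\end{proof}

\begin{definition}
Let $g=(g_1,\dots,g_m)$ be a map from an open subset of $P'_k$ to $\A^m_k$. A
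point $\xi$ is \emph{log critical} for $g$ if $dg_1,\dots,dg_m$ are linearly
dependent in the fiber of $\Omega^1(\log D)$ at $\xi$. This is a closed
condition.
\end{definition}

\begin{lemma}\label{lemma:ula}
Let $\cG$ be lisse on $P^\circ_k$ and tame along $D$. Away from the log critical
points, the extension of $\cG$ by zero is universally locally acyclic with
respect to $g$.
\end{lemma}

\begin{proof}
The image of $\Omega^1|_\xi\to\Omega^1(\log D)|_\xi$ is the cotangent space to
the stratum of $D$ through $\xi$. So if $\xi$ is not log critical, that stratum
is smooth over $\A^m$ at $\xi$. Hence, near $\xi$, the map $g$ is smooth and $D$
is a relative normal crossings divisor. The result follows from
\cite[Th.\ finitude, Appendice, 1.3.3]{SGA4h}.
\end{proof}

We will combine this with the following standard bound. We write $\pD^{\le a}$
for the complexes in perverse degrees at most $a$.

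\begin{lemma}\label{lemma:support}
If $\Phi\in\pD^{\le a}$ is a complex on a proper variety, supported in dimension
at most $\delta$, then $H^i(\Phi)=0$ for $i>a+\delta$.
\end{lemma}

\begin{proof}
The sheaf $\mathcal H^{a-j}(\Phi)$ is supported in dimension at most
$\min(j,\delta)$. It therefore contributes in degrees at most
$a-j+2\min(j,\delta)\le a+\delta$.
\end{proof}

\subsection{An exponential bound on Betti numbers}\label{subsection:betti}

When $p\le n$, a liftable sheaf can be wildly ramified on a slice, and its Betti
numbers there need not agree with those in characteristic $0$. An inequality
does survive in the middle degree. This is a mixed characteristic form of the
degeneration argument of Wan and Zhang \cite{WZ25}.

\begin{proposition}\label{proposition:betti}
Let $\cL$ be a liftable sheaf, let $\Lambda\subset\A^n_k$ be any affine
subspace, and put $Y:=\Lambda\cap\Conf_n$. Then
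\[
\sum_i\dim H^i_c(Y,\cL)\le2^{11n-4}\rk\cL.
\]
\end{proposition}

\begin{proof}
Let $h=\dim\Lambda$. The variety $Y$ is smooth and affine, and $h+1\le2^n$. By
duality, it suffices to show that $\dim H^i(Y,\cL^\vee)\le2^{10n-4}\rk\cL$ for
$0\le i\le h$. By the affine weak Lefschetz theorem
\cite[Corollary 3.4.1]{Kat93}, this group injects into the $i$th cohomology of
the intersection of $Y$ with a general affine subspace of dimension $i$.
Replacing $\Lambda$ by that subspace and dualizing, we only need to bound
$\dim H^h_c(Y,\cL)$.

Lift $\Lambda$ to an affine subspace over $W'$. Its intersection with $\Conf_n$
is a smooth affine scheme $a:\mathcal Y\to\Spec W'$ of relative dimension $h$.
Let $K:=Ra_!\cL$ and let $\iota$ be the inclusion of the closed point of
$\Spec W'$. By Gabber's affine Lefschetz theorem over a trait
\cite[Th\'eor\`eme 2.4]{Ill03} and duality, $Ra_!$ is left exact for the perverse
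$t$-structure. Since $\cL[h+1]$ is perverse, $\iota^!K$ is concentrated in
degrees at least $h+1$. Also $\mathcal H^j(K)=0$ for $j<h$, as the fibers are
smooth and affine. It follows that $\mathcal H^h(K)$ has no nonzero sections
supported at the closed point. In other words, specialization gives an injection
\[
H^h_c(Y,\cL)\hookrightarrow H^h_c(\mathcal Y_\C,\cL).
\]

It remains to show that $\mathcal Y(\C)$ is homotopy equivalent to a complex with
at most $2^{10n-4}$ cells. A monic polynomial $f$ is squarefree if and only if
\[
uf+vf'=1,\qquad\deg u\le n-2,\quad\deg v\le n-1
\]
has a solution. In that case this linear system in $(u,v)$ is invertible. So
$\mathcal Y(\C)$ is a closed submanifold of $\mathbb R^{2h+4n-2}$, cut out
transversally by $4n-2$ equations of degree at most $2$. The squared distance
from a general point is a proper Morse function on it. Using Lagrange
multipliers, its critical points are nondegenerate solutions of a system of
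$2h+8n-4$ equations of degree at most $2$ in as many unknowns. By B\'ezout's
theorem there are at most $2^{10n-4}$ of them.
\end{proof}

\section{The cohomology of a short interval}
\label{section:intervals}

In this section we prove a Lefschetz theorem for short intervals. It applies to
every liftable sheaf and makes no use of homological stability. Set
\[
\delta:=\lfloor n/p\rfloor-\lfloor m/p\rfloor\le\lceil h/p\rceil .
\]

\begin{theorem}\label{theorem:lefschetz}
Let $\cL$ be a liftable sheaf and $\Lambda$ a short interval of dimension $h$.
For $i>h+\delta+1$ there is a Frobenius equivariant isomorphism
\[
H^i_c(\Lambda^\circ,\cL)\simeq H^{i+2m}_c(\Conf_n,\cL)(m).
\]
The same isomorphism holds over $\C$, for any lisse sheaf $\cL$, with $\delta=0$.
\end{theorem}

We give the proof in \S\ref{subsubsection:proof-lefschetz}, after locating the
points where the interval fails to be transverse to the boundary. Over $\C$, read
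``prime to $p$'' as ``nonzero'' throughout.

\begin{notation}\label{notation:interval}
Write $f_x=t^n+a_1(x)t^{n-1}+\dots+a_n(x)$, and suppose $\Lambda$ is given by
$a_i=b_i$ for $1\le i\le m$. Let $X\subset\PP^n$ be defined by
\[
a_i(x_1,\dots,x_n)-b_ix_0^i=0\qquad(1\le i\le m).
\]
On each standard chart, dehomogenizing these equations gives a map $g$ to $\A^m$
whose zero fiber is $X$. Fix a resolution $\beta:P'\to\PP^n$. Whether a point of
$\beta^{-1}(X)$ is log critical for $g\circ\beta$ does not depend on the chart.
Let $B\subset X$ be the image of the log critical points of $\beta^{-1}(X)$. It
is closed.
\end{notation}

\begin{lemma}\label{lemma:interval-critical}
We have $\dim B\le\delta$.
\end{lemma}

\begin{proof}
Let $[x_0:\dots:x_n]\in X$. Let $y_1,\dots,y_u$ be the distinct roots of $f_x$
whose multiplicities $n_1,\dots,n_u$ are prime to $p$. We first show that $u<m$
if the point lies in $B$.

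Translating all of the $x_a$ with $a\ge1$ and $x_a=y_j$ at once gives a vector
parallel to every boundary hyperplane through the point. The derivative of $f_x$
along this vector is
\[
-\frac{n_jf_x}{t-y_j}=-n_jf_x\cdot\sum_{i\ge0}y_j^it^{-i-1}.
\]
So the derivative of $(a_1,\dots,a_m)$ is the image of
$-n_j(1,y_j,\dots,y_j^{m-1})$ under a unitriangular matrix independent of $j$.
If $u\ge m$, these vectors span $k^m$. In a chart, we then have constant vector
fields, tangent to the boundary near the point, whose images under $dg$ span
$k^m$. By Lemma~\ref{lemma:vector-fields}, no point above it is log critical.

Now suppose that the point lies in $B$ and that $x_0=0$. Then
$a_1=\dots=a_m=0$, so Newton's identities give $\sum_jn_jy_j^i=0$ for
$1\le i\le m$. As $u<m$, the Vandermonde determinant shows that no $y_j$ is
nonzero. Over $\C$ this forces $x=0$, which is impossible. In characteristic $p$
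it gives
\[
f_x=t^{\,n-p\lfloor n/p\rfloor}F^p,
\]
where $F$ is monic of degree $\lfloor n/p\rfloor$ and the $\lfloor m/p\rfloor$
coefficients following its leading one vanish. Such $x$ form a cone of dimension
$\delta$. So $B\cap\{x_0=0\}$ has dimension at most $\delta-1$, and is empty if
$\delta=0$. Since $B$ is projective, $\dim B\le\delta$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{theorem:lefschetz}}
\label{subsubsection:proof-lefschetz}

Let $\cF$ be the extension of $\widetilde\cL$ by zero to $\PP^n$, and let
$\iota:X\to\PP^n$ be the inclusion. The cup product of the classes of the $m$
divisors defining $X$ lies in $H^{2m}_X(\PP^n,E(m))$. It defines a map
\[
\gamma:\iota^*\cF(-m)[-2m]\to\iota^!\cF,
\]
which is compatible with $S_n$ and with Frobenius.

The sheaf $\cF$ is the pushforward along the proper map $\beta$ of the extension
of $\widetilde\cL$ by zero to $P'$. By Lemmas~\ref{lemma:comparison} and
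\ref{lemma:ula}, it is therefore universally locally acyclic with respect to $g$
near each point of $X-B$. On a chart, our class is the pullback under $g$ of the
class of $0\in\A^m$. So $\gamma$ is an isomorphism on $X-B$, by
\cite[Th.\ finitude, Appendice, 2.10]{SGA4h} applied to $\A^m-\{0\}\to\A^m$.

We next bound the cone of $\gamma$. The sheaf $\iota^*\cF$ is extended by zero
from $\widetilde{\Lambda^\circ}$, which has dimension $h$. Hence the source of
$\gamma$ lies in $\pD^{\le h+2m}=\pD^{\le n+m}$. Since $\cF\in\pD^{\le n}$ and
$X$ is locally defined by $m$ equations, the target lies in $\pD^{\le n+m}$ as
well \cite[4.1.10]{BBD82}. By Lemmas~\ref{lemma:support} and
\ref{lemma:interval-critical}, the cone has no cohomology above degree
$n+m+\delta$. So $\gamma$ is an isomorphism on $H^j$ for $j>n+m+\delta+1$.

Finally, $\PP^n-X$ is a union of $m$ affine open sets, so Artin vanishing gives
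$H^j(\PP^n-X,\cF)=0$ for $j\ge n+m$. Thus $H^j(X,\iota^!\cF)\to H^j(\PP^n,\cF)$
is an isomorphism for $j>n+m$. Composing these two isomorphisms with $j=i+2m$, we
obtain
\[
H^i_c(\widetilde{\Lambda^\circ},\widetilde\cL)(-m)\simeq
H^{i+2m}_c(\PConf_n,\widetilde\cL)\qquad\text{for }i>h+\delta+1.
\]
Taking $S_n$-invariants finishes the proof.\qed

\begin{corollary}\label{corollary:transfer}
For $\cL$ a liftable sheaf and $\Lambda$ a short interval of dimension $h$,
\[
\Bigl|\sum_{f\in\Lambda^\circ(\F_q)}\tr_\cL(f)
-q^{h-n}\sum_{f\in\Conf_n(\F_q)}\tr_\cL(f)\Bigr|
\le2^{11n}(\rk\cL)\,q^{(h+\lceil h/p\rceil+1)/2}.
\]
\end{corollary}

\begin{proof}
Apply the trace formula to both sums. The groups matched by
Theorem~\ref{theorem:lefschetz} cancel. Each remaining eigenvalue contributes at
most $q^{(h+\delta+1)/2}$, and Proposition~\ref{proposition:betti} bounds how
many there are.
\end{proof}

\begin{example}
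Let $q$ and $n$ be odd and let $\chi_f$ be the quadratic character attached to
$y^2=f$. Then $L(\frac12,\chi_f)^a$ is an alternating sum of trace functions of
liftable sheaves of total rank $2^{a(n-1)}$, namely tensor products of exterior
powers of the normalized first cohomology of this curve. So for $q$ large in terms
of $a$ and $\varepsilon$, its average over any short interval with
$h\ge\varepsilon n$ agrees with its average over all of $\Conf_n(\F_q)$, up to an
error exponentially small in $n$. The latter average is computed in
\cite{BDPW23,MPPRW24}.
\end{example}

\section{The cohomology of a progression}
\label{section:progressions}

Theorem~\ref{theorem:lefschetz} fails for progressions, even for the constant
sheaf, because the density of squarefree polynomials in a progression depends on
the modulus. We instead compare the progressions of a given modulus with one
another. In \S\ref{subsection:lisse} we show that their cohomology in large
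degrees is locally constant. In \S\ref{subsection:mean-square} we deduce
Proposition~\ref{proposition:progression}, the main result of this section.

\begin{notation}\label{notation:progression}
Fix $M\in\F_q[t]$ monic and squarefree of degree $m$, with roots $S\subset k$.
Let $T$ be the torus over $\F_q$ with $T(R)=(R[t]/M)^\times$, so that
$T_k=\mathbb G_m^S$. Reduction modulo $M$ is a map $\pi:U_S\to T$ over $\F_q$.
Its fibers over $T(\F_q)$ are the sets $\Lambda^\circ$, for $\Lambda$ a
progression of modulus $M$.

In this section $\PP^n$ is the space of nonzero polynomials $F$ of degree at most
$n$ up to scaling, or equivalently of effective divisors of degree $n$ on
$\PP^1$. Write $z(F)$ for the coefficient of $t^n$, and set
\[
\overline U:=\{(\alpha,[F])\in T\times\PP^n\;:\;F\equiv z(F)\alpha\bmod M\}.
\]
This is a $\PP^h$-bundle over $T$ containing $U_S$ as an open set. In each fiber,
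the hyperplane $z=0$ consists of the divisors $S+\infty+\Delta$, with $\Delta$
effective of degree $h-1$.
\end{notation}

\subsection{Varying the residue class}\label{subsection:lisse}

The functions $\pi_s=\prod_a(s-x_a)$, for $s\in S$, are units on
$\widetilde U_S$. On a resolution, each is locally a unit times a Laurent
monomial in the equations of the boundary. By principalization of monomial ideals
\cite{Gow05}, there is a resolution $P'\to(\PP^1)^n_k$ on which every $\pi_s$
extends to a morphism to $\PP^1$. Let $Q\subset P'$ be the open set where all the
$\pi_s$ take values in $\mathbb G_m$. Then $Q$ is proper over $T_k$, and
$\widetilde U_S\to U_S$ extends to a proper map $Q\to\overline U_k$ over $T_k$.
Let $B\subset\overline U_k$ be the image of the log critical points of
$Q\to T_k$. It is closed.

\begin{lemma}\label{lemma:progression-critical}
Every fiber of $B\to T_k$ has dimension at most $h/p$.
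\end{lemma}

\begin{proof}
Let $\xi\in Q$ be log critical, and let $\sum_yn_y[y]$ be the corresponding
divisor on $\PP^1$. Some nonzero combination $\omega=\sum_s\lambda_s\,d\log\pi_s$
vanishes in the fiber of $\Omega^1(\log D)$ at $\xi$. We have
\[
\omega=\sum_{a=1}^nx_a^*\eta,\qquad\text{where}\quad
\eta:=\sum_{s\in S}\lambda_s\frac{dt}{t-s}\ne0.
\]
For $y\notin S\cup\{\infty\}$, consider the vector field that translates all the
roots at $y$ at once. For $y\in S\cup\{\infty\}$, consider the vector field that
rescales all the roots at $y$ at once, in the coordinate $t-y$ or $1/t$. These
are tangent to the boundary near the image of $\xi$ in $(\PP^1)^n$. By
Lemma~\ref{lemma:vector-fields}, their pairings with $\omega$ vanish at $\xi$.
The pairings are regular functions near that point of $(\PP^1)^n$, and evaluating
them gives
\begin{equation}\label{equation:critical}
n_y\,\eta(y)=0\ \text{ for }y\notin S\cup\{\infty\},\qquad
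n_y\res_y\eta=0\ \text{ for }y\in S\cup\{\infty\}.
\end{equation}

Now suppose the divisor lies on $z=0$, so that it equals $S+\infty+\Delta$. Let
$b\ge2$ be the number of poles of $\eta$, all of which are simple. Then $\eta$
has $b-2$ zeros. Let $u$, respectively $v$, be the number of points of $\Delta$
outside $S\cup\{\infty\}$ with multiplicity prime to $p$, respectively divisible
by $p$. By \eqref{equation:critical}, $u\le b-2$, and $\Delta$ has multiplicity at
least $p-1$ at each pole of $\eta$. Hence
\[
h-1\ge(p-1)b+u+pv\ge p(u+v)+2(p-1),
\]
so $u+v\le h/p-1$. The divisors $\Delta$ with at most $h/p-1$ points outside
$S\cup\{\infty\}$ form a set of dimension at most $h/p-1$. Thus a fiber of $B$
meets the hyperplane $z=0$ in a set which is empty or has dimension at most
$h/p-1$. As the fiber is closed in $\PP^h$, the lemma follows.
\end{proof}

\begin{proposition}\label{proposition:lisse}
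For $\cL$ a liftable sheaf, $R^i\pi_!\cL$ is lisse on $T$ whenever
$i>h+\lfloor h/p\rfloor+1$.
\end{proposition}

\begin{proof}
Let $\cF$ be the extension of $\cL$ by zero to $\overline U_k$. It is a direct
summand of the pushforward from $Q$ of the extension of $\widetilde\cL$ by zero.
By Lemmas~\ref{lemma:comparison} and \ref{lemma:ula}, it is universally locally
acyclic over $T_k$ outside $B$.

Pull back along any map from a strictly henselian trait to $T_k$. The restriction
of $\cF$ to each fiber lies in $\pD^{\le h}$, and hence so do its nearby cycles
\cite[4.4.2]{BBD82}. So its vanishing cycles lie in $\pD^{\le h}$ and are
supported on a fiber of $B$. By Lemmas~\ref{lemma:support} and
\ref{lemma:progression-critical}, they have no cohomology above degree
$h+\lfloor h/p\rfloor$. Every specialization map of $R^i\pi_!\cL$ is therefore an
isomorphism in the stated range.
\end{proof}

\subsection{From a mean square to a single residue class}
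\label{subsection:mean-square}

We need two more lemmas. The first is a nonresonance statement of the kind
familiar for hyperplane arrangements \cite{CDO03}.

\begin{lemma}\label{lemma:nonresonance}
Let $\cL$ be a local system on $U_S(\C)$ with finite monodromy. For all but
finitely many Kummer sheaves $\cK$, we have $H^i_c(U_S(\C),\cL\otimes\cK)=0$ for
$i>n$.
\end{lemma}

\begin{proof}
Let $N$ be the order of the monodromy group of $\cL$. After excluding finitely
many $\cK$, there is an $s\in S$ such that the monodromy $\zeta$ of $\cK$ around
$f(s)=0$ has order greater than $nN$. Let $A\subset\PP^n$ be the affine space of
divisors not containing $s$, and let $\cG$ be the extension of $\cL\otimes\cK$ by
zero to $A$. We claim that the derived pushforward of $\cG$ to $\PP^n$ vanishes
outside $A$. Granting this, $H^i_c(U_S,\cL\otimes\cK)=H^i(A,\cG)$, which is zero
for $i>n$ by Artin vanishing.

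A divisor with multiplicity $a\ge1$ at $s$ has a basis of neighborhoods
$V=\operatorname{Sym}^a(\mathbb D)\times V'$, where $\mathbb D$ is a small disc
centered at $s$. Rotation of $\mathbb D$ gives a circle action on $V$ preserving
$V\cap A$ and $V\cap U_S$. Parallel transport through one full rotation is an
automorphism $\tau$ of $\cG|_{V\cap A}$. By homotopy invariance, $\tau$ acts as
the identity on $H^*(V\cap A,\cG)$. On the other hand, each eigenvalue of $\tau$
on a stalk is $\zeta^a$ times an $N$th root of unity, and so differs from $1$.
Thus $\tau-1$ is an automorphism of the sheaf, and $H^*(V\cap A,\cG)=0$.
\end{proof}

The second is a standard form of orthogonality of trace functions.

\begin{lemma}\label{lemma:orthogonality}
Let $\mathcal E=\sum_an_a[\cG_a]$ be an integer combination of pairwise
nonisomorphic irreducible lisse sheaves on $T$, each pure of weight greater than
a real number $w$. If
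\[
\sum_{\alpha\in T(\F_{q^e})}|\tr_{\mathcal E}(\alpha)|^2=O(q^{e(m+w)})
\qquad\text{as }e\to\infty,
\]
then $\mathcal E=0$.
\end{lemma}

\begin{proof}
Otherwise, let $w'>w$ be the largest weight of a $\cG_a$ with $n_a\ne0$. For
$\cG_a$ and $\cG_b$ of weight $w'$, let $V_{ab}$ be the geometric coinvariants of
$\cG_a\otimes\cG_b^\vee$. The trace formula gives
\[
q^{-e(m+w')}\sum_\alpha|\tr_{\mathcal E}(\alpha)|^2
=\sum_{a,b}n_an_b\tr(\mathrm{Frob}^e\mid V_{ab})+o(1).
\]
A tensor product of semisimple representations in characteristic $0$ is
semisimple. So Frobenius acts semisimply on $V_{ab}$, with eigenvalues of
absolute value $1$. By Schur's lemma, the eigenvalue $1$ has multiplicity $1$ if
$a=b$ and $0$ otherwise. The Ces\`aro means of the right side therefore tend to
the sum of $n_a^2$ over the $\cG_a$ of weight $w'$, which is positive. But the
left side tends to $0$.
\end{proof}

\begin{proposition}\label{proposition:progression}
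Let $\cL$ be a liftable sheaf with finite monodromy and let $\nu$ be a real
number. Suppose that $H^i_c(U_S(\C),\cL\otimes\cK)=0$ for all $i>2n-\nu$ and all
Kummer sheaves $\cK$. Put $w:=\max\{h+\lceil h/p\rceil+1,\ 2h-\nu\}$. Then every
progression $\Lambda$ of modulus $M$ satisfies
\[
\Bigl|\sum_{f\in\Lambda^\circ(\F_q)}\tr_\cL(f)\Bigr|\le2^{11n}(\rk\cL)\,q^{w/2}.
\]
\end{proposition}

\begin{proof}
In this proof, implied constants may depend on everything except the integer
$e\ge1$ and the point or character in question. For $\alpha\in T(\F_{q^e})$ and
$\chi$ a character of $T(\F_{q^e})$, set
\[
\Sigma(\alpha):=\sum_{\substack{f\in U_S(\F_{q^e})\\ \pi(f)=\alpha}}\tr_\cL(f),
\qquad
\widehat\Sigma(\chi):=\sum_\alpha\chi(\alpha)\Sigma(\alpha).
\]
The Lang isogeny attaches to $\chi$ a Kummer sheaf $\cK_\chi$, and
$\widehat\Sigma(\chi)$ is the alternating trace of Frobenius on
$H^*_c(U_S,\cL\otimes\cK_\chi)$. For fixed $e$, distinct characters give
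geometrically nonisomorphic sheaves. These sheaves lift to $W'$, so by
Lemma~\ref{lemma:comparison} their cohomology can be computed over $\C$. In
particular, it has dimension $O(1)$.

Our hypothesis now gives $\widehat\Sigma(\chi)=O(q^{e(n-\nu/2)})$ for all $\chi$.
Lemma~\ref{lemma:nonresonance} gives $\widehat\Sigma(\chi)=O(q^{en/2})$ for all but
$O(1)$ characters. By Parseval's identity and $n=m+h$,
\begin{equation}\label{equation:parseval}
\sum_\alpha|\Sigma(\alpha)|^2
=\frac1{|T(\F_{q^e})|}\sum_\chi|\widehat\Sigma(\chi)|^2
=O\bigl(q^{e(m+h)}+q^{e(m+2h-\nu)}\bigr)=O(q^{e(m+w)}).
\end{equation}

The function $\Sigma$ is the trace function of $\sum_i(-1)^i[R^i\pi_!\cL]$. The
terms with $i\le w$ have weights at most $w$. The terms with $i>w$ are lisse by
Proposition~\ref{proposition:lisse}, and their irreducible constituents are pure
\cite[3.4.1]{Del80}. Let $\mathcal E$ be the alternating sum of those
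constituents which have weight greater than $w$. Then
$\Sigma(\alpha)-\tr_{\mathcal E}(\alpha)$ is a signed sum of eigenvalues of
Frobenius on the cohomology of the fiber over $\alpha$, each of absolute value at
most $q^{ew/2}$. By Proposition~\ref{proposition:betti},
\begin{equation}\label{equation:pointwise}
|\Sigma(\alpha)-\tr_{\mathcal E}(\alpha)|\le2^{11n}(\rk\cL)\,q^{ew/2}.
\end{equation}
Together, \eqref{equation:parseval} and \eqref{equation:pointwise} show that
$\mathcal E$ satisfies the hypothesis of Lemma~\ref{lemma:orthogonality}. So
$\mathcal E=0$, and \eqref{equation:pointwise} with $e=1$ is the desired bound.
\end{proof}

\section{Computing the moments}
\label{section:moments}

We now apply the preceding sections to Hurwitz spaces. We first prove the general
theorem and then specialize it to class groups and to fields of degree $d$.

\begin{theorem}\label{theorem:main}
Let $G$ be a finite group generated by a conjugacy class $c$. Let $I,J$ be as in
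Theorem~\ref{theorem:ll}, and $\theta$ as in \eqref{equation:theta}. For every
Hurwitz cover $Z$ of type $(G,c)$ and every slice $\Lambda$ of dimension $h$ in
degree $n$,
\[
\Bigl|\sum_{f\in\Lambda^\circ(\F_q)}\bigl(|Z_f(\F_q)|-\kappa(Z)\bigr)\Bigr|
\le2^{11n}(\deg Z)\,q^\theta.
\]
\end{theorem}

\begin{proof}
Let $\phi:Z\to\Conf_{n,W}$ and $a:\Conf_{n,W}\to\Spec W$ be the structure maps.
As $\phi_*E$ has finite monodromy, we can write
$\phi_*E=a^*a_*\phi_*E\oplus\cL$. By Lemma~\ref{lemma:comparison}, the first
summand restricts, over $k$ and over $\C$, to the constant sheaf of functions on
the set of components of $Z$. So $\cL$ is a liftable sheaf of rank at most
$\deg Z$, and $\tr_\cL(f)=|Z_f(\F_q)|-\kappa(Z)$. Moreover, $\cL_\C$ is a direct sum
of sheaves of the kind considered in Lemma~\ref{lemma:twisted-vanishing}. Put
$\nu:=(n-J)/I$.

If $\Lambda$ is a progression, the theorem is now
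Proposition~\ref{proposition:progression}. If $\Lambda$ is a short interval,
Lemmas~\ref{lemma:twisted-vanishing} and \ref{lemma:comparison} give
$H^j_c(\Conf_{n,k},\cL)=0$ for $j>2n-\nu$. By Theorem~\ref{theorem:lefschetz},
$H^i_c(\Lambda^\circ,\cL)=0$ for $i>2\theta$. We conclude using the trace formula
and Proposition~\ref{proposition:betti}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{theorem:topology}}
Let $\cL$ be as in Lemma~\ref{lemma:twisted-vanishing}. For $i<h-1$, Poincar\'e
duality and Theorem~\ref{theorem:lefschetz} give
\[
H_i(\Lambda^\circ,\cL)\simeq H^{2h-i}_c(\Lambda^\circ,\cL)
\simeq H^{2n-i}_c(\Conf_n,\cL).
\]
This vanishes if $i<(n-J)/I$, which proves the first claim. For $i>h$, neither
space has homology, since both are affine of dimension $h$.\qed

\subsubsection{Proof of Theorem~\ref{theorem:cl}}
Let $G=H\rtimes\Z/2\Z$, with $\Z/2\Z$ acting by inversion, and let $c$ be its
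class of involutions. Let $C_f$ be the smooth projective model of $y^2=f$. Since
$f$ is monic, $C_f$ has one point at infinity for $n$ odd and two for $n$ even,
and these are rational. The groups $H^1_c(\{y^2=f\},H)$ form a finite \'etale
cover of $\Conf_{n,W}$ of degree $|H|^{n-1}$. It parameterizes $H$-torsors over
$C_f$ with a trivialization at each point at infinity. Let $Z$ be the open and
closed subscheme where the torsor is geometrically connected.

These objects have no nontrivial automorphisms, so $Z_f(\F_q)$ is the set of
those defined over $\F_q$. By class field theory, $H$-torsors over $C_f$ which
split at infinity correspond to homomorphisms $\Cl(\mathscr O_f)\to H$. Such a
torsor has a rational point, so it is geometrically connected exactly when the
homomorphism is surjective. Counting trivializations up to isomorphism, we find
\[
|Z_f(\F_q)|=\begin{cases}
|\Surj(\Cl(\mathscr O_f),H)|&\text{if $n$ is odd,}\\
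|H|\cdot|\Surj(\Cl(\mathscr O_f),H)|&\text{if $n$ is even.}
\end{cases}
\]

Over $\C$, the hyperelliptic involution acts by $-1$ on $H^1(C_f,H)$. Hence a
connected $H$-torsor over $C_f$ is a $G$-cover of the line with inertia in $c$.
For $n$ even, the lift of the involution can be chosen to exchange the two marked
points. Thus $Z_\C$ is covered by the part of $\CHur^{G,c}_n$ whose boundary
monodromy is trivial, for $n$ even, or a fixed element of $c$, for $n$ odd. In
particular, $Z$ is a Hurwitz cover. By \cite[Lemma 2.0.4]{LL24a}, $Z_\C$ has at
most $|\wedge^2H|$ components for $n$ large.

The cup square of a torsor is an antisymmetric element of
$H^2(C_f,H\otimes H)=(H\otimes H)(-1)$. As $|H|$ is odd, this gives a morphism
$Z\to(\wedge^2H)(-1)$ over $W$. Over $\C$, in a symplectic basis $a_i,b_i$ of
$H_1(C_f,\Z)$, it sends $\psi:H_1(C_f,\Z)\to H$ to
$\sum_i\psi(a_i)\wedge\psi(b_i)$. For $n$ large, every value is attained by some
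surjective $\psi$. So the geometric components of $Z$ are identified with
$(\wedge^2H)(-1)$, and $\kappa(Z)=|(\wedge^2H)[q-1]|$. After enlarging $J$ so
that this holds for all $n>J$, the result follows from
Theorem~\ref{theorem:main}.\qed

\subsubsection{Proof of Theorem~\ref{theorem:sd}}
Let $G=S_d$ and let $c$ be the class of transpositions. Let $Z$ parameterize
geometrically connected degree $d$ covers of $\A^1$ which are simply branched
over the roots of $f$ and unramified elsewhere. As $p>d$, this is finite \'etale
over $\Conf_{n,W}$ by \cite[XIII, 2.9]{SGA1}. Over $\C$ it is the quotient of
$\CHur^{G,c}_n$ by conjugation, so it is a Hurwitz cover of degree at most
$\binom d2^n$.

These covers have monodromy group $S_d$, and so have no nontrivial automorphisms.
A field counted by $N_d(f)$ is geometrically connected, since a constant field of
degree $e>1$ would make $f$ an $e$th power. Hence $|Z_f(\F_q)|=N_d(f)$. For $n$
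large, the geometric components of $Z$ are indexed by the cycle type at infinity,
which can be any class of sign $(-1)^n$. This follows from
\cite[Theorem 3.1]{Woo21}, as $H_2(S_d,c)=0$. Frobenius preserves the cycle type,
so $\kappa(Z)=\sigma$. Enlarge $J$ and apply Theorem~\ref{theorem:main}.\qed

\medskip

To turn these estimates into averages, we need to know that a slice contains many
squarefree polynomials.

\begin{lemma}\label{lemma:squarefree}
Fix $\varepsilon>0$ and $q$ sufficiently large in terms of $\varepsilon$. For $n$
large, every slice with $h\ge\varepsilon n$ satisfies
$|\Lambda^\circ(\F_q)|\ge q^h/2$.
\end{lemma}

\begin{proof}
For short intervals, apply Corollary~\ref{corollary:transfer} to the constant
sheaf, using $|\Conf_n(\F_q)|=q^n-q^{n-1}$.

Let $\Lambda$ be a progression. A monic irreducible $g$ of degree $e\le h/2$ has
$g^2\mid f$ for at most $q^{h-2e}$ elements $f\in\Lambda$. Together these $g$
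remove at most $q^h/(q-1)$ elements.

Now let $e>h/2$. In the fiber $\PP^h$ of Notation~\ref{notation:progression},
consider the closed set of divisors containing $2\Gamma$ for some effective
$\Gamma$ of degree $e$. Write $\Gamma=\Gamma_1+\Gamma_2$, with $\Gamma_1$ supported
on $S\cup\{\infty\}$ and $\Gamma_2$ supported off it. On the hyperplane $z=0$, the
condition forces $\Delta\ge\Gamma_1+2\Gamma_2$, which leaves a set of dimension at
most $h-1-e$. So the closed set has dimension at most $\max(0,h-e)\le h/2$. The
pairs of monic polynomials $(g,g')$ with $\deg g=e$ and $g^2g'\in\Lambda$ therefore
form a scheme of dimension at most $h/2$, cut out by $m$ equations of degree at
most $3$. By B\'ezout's theorem it has at most $3^mq^{h/2}$ rational points.
Summing over $e$, we obtain
\[
|\Lambda^\circ(\F_q)|\ge q^h-\frac{q^h}{q-1}-n3^nq^{h/2},
\]
which suffices.
\end{proof}

\subsubsection{Proof of Corollary~\ref{corollary:cl}}
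The first entry in \eqref{equation:theta} is at most $\frac h2+\frac h{2p}+1$.
As $p\ge3$, we have $\theta-h\le\max\{1-\varepsilon n/3,\,-(n-J)/(2I)\}$. So
$(2^{11}|H|)^nq^{\theta-h}\to0$ once $q$ is large, and (1) follows from
Theorem~\ref{theorem:cl} and Lemma~\ref{lemma:squarefree}. If $h\le(n-J)/I$, the
second entry in \eqref{equation:theta} is at most $h/2$. Finally,
$(2^{11}|H|)^n\le q^{\varepsilon h}$ once $q\ge(2^{11}|H|)^{1/\varepsilon^2}$. This
gives (2).\qed

\begin{thebibliography}{MPPRW24}

\bibitem[BBD82]{BBD82}
A.~Beilinson, J.~Bernstein, and P.~Deligne.
Faisceaux pervers. \emph{Ast\'erisque}, 100, 1982.

\bibitem[BDPW23]{BDPW23}
J.~Bergstr\"om, A.~Diaconu, D.~Petersen, and C.~Westerland.
Hyperelliptic curves, the scanning map, and moments of families of quadratic
$L$-functions. arXiv:2302.07664, 2023.

\bibitem[BTT24]{BTT24}
M.~Bhargava, T.~Taniguchi, and F.~Thorne.
Improved error estimates for the Davenport--Heilbronn theorems.
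\emph{Math. Ann.}, 389, 2024.

\bibitem[CDO03]{CDO03}
D.~Cohen, A.~Dimca, and P.~Orlik.
Nonresonance conditions for arrangements.
\emph{Ann. Inst. Fourier}, 53, 2003.

\bibitem[Del80]{Del80}
P.~Deligne. La conjecture de Weil II.
\emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[DP95]{DP95}
C.~De Concini and C.~Procesi.
Wonderful models of subspace arrangements.
\emph{Selecta Math.}, 1:459--494, 1995.

\bibitem[EVW16]{EVW16}
J.~S. Ellenberg, A.~Venkatesh, and C.~Westerland.
Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over
function fields. \emph{Ann. of Math. (2)}, 183:729--786, 2016.

\bibitem[Gow05]{Gow05}
R.~A. Goward, Jr.
A simple algorithm for principalization of monomial ideals.
\emph{Trans. Amer. Math. Soc.},  357, 2005.

\bibitem[Hoo91]{Hoo91}
C.~Hooley. On the number of points on a complete intersection over a finite
field. With an appendix by N.~M. Katz.
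\emph{J. Number Theory}, 38:338--358, 1991.

\bibitem[Ill03]{Ill03}
L.~Illusie. Perversit\'e et variation.
\emph{Manuscripta Math.}, 112:271--295, 2003.

\bibitem[Kat93]{Kat93}
N.~M. Katz. Affine cohomological transforms, perversity, and monodromy.
\emph{J. Amer. Math. Soc.}, 6:149--222, 1993.

\bibitem[KLST25]{KLST25}
P.~Koymans, R.~J. Lemke Oliver, E.~Sofos, and F.~Thorne.
Asymptotics for $6$-torsion and $D_6$-extensions. arXiv:2512.21920, 2025.

\bibitem[LL24a]{LL24a}
A.~Landesman and I.~Levy.
An alternate computation of the stable homology of dihedral group Hurwitz spaces.
arXiv:2410.22222, 2024.

\bibitem[LL24b]{LL24b}
A.~Landesman and I.~Levy.
The Cohen--Lenstra moments over function fields via the stable homology of
non-splitting Hurwitz spaces. arXiv:2410.22210, 2024.

\bibitem[LL25a]{LL25a}
A.~Landesman and I.~Levy.
Homological stability for Hurwitz spaces and applications.
arXiv:2503.03861, 2025.

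\bibitem[LL25b]{LL25b}
A.~Landesman and I.~Levy.
The stable homology of Hurwitz modules and applications.
arXiv:2510.02068, 2025.

\bibitem[Ma26]{Ma26}
Z.~Y. Ma. Optimal homological stability: bounding secondary terms of
Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$. arXiv:2611.23721, 2026.

\bibitem[MPPRW24]{MPPRW24}
J.~Miller, P.~Patzt, D.~Petersen, and O.~Randal-Williams.
Uniform twisted homological stability. arXiv:2402.00354, 2024.

\bibitem[Saw21]{Saw21}
W.~Sawin. Square-root cancellation for sums of factorization functions over short
intervals in function fields. \emph{Duke Math. J.}, 170, 2021.

\bibitem[Saw24]{Saw24}
W.~Sawin. Square-root cancellation for sums of factorization functions over
squarefree progressions in $\F_q[t]$. \emph{Acta Math.}, 233, 2024.

\bibitem[SGA1]{SGA1}
A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental}.
Lecture Notes in Math. 224. Springer, 1971.

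\bibitem[SGA4$\frac12$]{SGA4h}
P.~Deligne. \emph{Cohomologie \'etale}.
Lecture Notes in Math. 569. Springer, 1977.

\bibitem[TT13]{TT13}
T.~Taniguchi and F.~Thorne.
Secondary terms in counting functions for cubic fields.
\emph{Duke Math. J.}, 162, 2013.

\bibitem[Woo21]{Woo21}
M.~M. Wood. An algebraic lifting invariant of Ellenberg, Venkatesh, and
Westerland. \emph{Res. Math. Sci.}, 8, Paper No. 21, 2021.

\bibitem[WZ25]{WZ25}
D.~Wan and D.~Zhang.
Betti number bounds for varieties and exponential sums. arXiv:2501.12623, 2025.

\end{thebibliography}

\end{document}
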